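\documentclass[12pt,twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\font\Russ=wncyr10 scaled\magstep 1
\def\Sha{\hbox{\Russ\char88}}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\MH}{\mathfrak{M}_H(G)}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ker}{Ker}
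\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inv}{inv}

\begin{document}
\title{Harris's torsion conjecture for a dense set of\\
ordinary modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Before one can speak of a main conjecture for a motive over a $p$-adic Lie
extension, one has to know that the dual of its Selmer group is a torsion
module over the Iwasawa algebra. For an elliptic curve which is ordinary at
$p$, and the field of its $p$-power division points, this is a conjecture
going back to Harris \cite{Ha} (see \cite{CH}). It underlies the arithmetic
part of the work of Coates, Fukaya, Kato, Sujatha and Venjakob \cite{CFKSV}.
We prove here, for every $p\geq 5$, that the conjecture and the vanishing of
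the $\mu$-invariant hold on a $p$-adically dense open set of ordinary
semistable newforms of weight two whose Galois image is the whole of
$GL_2(\Zp)$.

We first recall why the question is difficult. If the Galois group is
$\Zp^d$, a finitely generated module with finite coinvariants is torsion, so
that one can often work at the bottom of the tower. An argument of this type
also applies to false Tate curve extensions \cite{HV}. For open subgroups of
$GL_2(\Zp)$ the underlying algebraic statement is false \cite{BH}. What
remains is Nakayama's lemma modulo $p$, which gives the criterion of Coates
and Howson (\cite{CH}, see also \cite[Proposition 5.6]{CFKSV}). It asks for a
number field $L$ in the tower, above which the tower is pro-$p$, such that
the dual Selmer group over $L^{\cyc}$ is finitely generated over $\Zp$. When
the Galois group is $GL_2(\Zp)$, the Galois closure of $L$ is insoluble. Such
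fields lie outside the scope of Kato's theorem \cite{Ka}, and of the recent
theorem of Geng and Zhai \cite{GZ} on $\mu$-invariants over $\Q$. We know of
no elliptic curve or newform with full image for which the conjecture had
been proved.

Let $\cN$ be the set of those representations of $\Gal(\bar\Q/\Q)$ in
$G=GL_2(\Zp)$ which are surjective modulo $p$, and which are attached to
ordinary newforms of weight two, trivial character, and squarefree level
prime to $p$. By \cite{Ma}, it contains the Tate module of every semistable
elliptic curve over $\Q$ with good ordinary reduction at $p\geq 11$. For
$\rho$ in $\cN$, let $F_\infty$ be the field cut out by $\rho$, and let
$K_\infty$ be its subfield fixed by the scalars $1+p\Zp$. Thus $K_\infty$ has
degree $p-1$ over the $PGL_2(\Zp)$-extension defined by $\rho$. Our main
result (Theorem \ref{main}) says that {\it every member of $\cN$ is
congruent, modulo any given power of $p$, to a member $\rho$ whose dual
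Selmer group over $K_\infty$ is torsion with $\mu=0$; and for every member of
$\cN$ sufficiently close to such a $\rho$, the dual Selmer group over its own
field $F_\infty$ is a torsion $\La(G)$-module without $p$-torsion.} The first
assertion concerns a tower with no cyclotomic variable, of the kind studied
in \cite{CSS} and \cite{RS}. Its layers $K_n$ have degree a constant times
$p^{3n}$, and we show that the Selmer groups and class groups of these layers
have $p$-rank $O(p^{2n})$. We also deduce (Theorem \ref{MH}) that the
$\MH$-conjecture of \cite{CFKSV}, if it holds for all lifts in $\cN$ of a
given representation modulo $p$, implies Iwasawa's conjecture $\mu=0$ for the
splitting field of that representation, and Greenberg's conjecture $\mu=0$
for all of the lifts.

The proof is a descent on an integer $r(\rho)$, the rank of a residual Selmer
group over a skew field. If $r(\rho)>0$, we evaluate two Selmer cocycles at a
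suitable element of the Galois group, and obtain an element of the skew field
which has a pole (\S 2 and \S 3). This step rests on a theorem of Ardakov,
Wei and Zhang \cite{AWZ}. In \S 4 we alter $\rho$ modulo a high power of $p$,
by allowing ramification at two primes whose Frobenius elements approximate
the chosen element. Global reciprocity and the pole then force the rank to
drop. Lowering a Selmer rank by means of auxiliary primes is a familiar idea
over number fields (see, for example, \cite{MR}). The new point is to do it
for a rank over the Iwasawa algebra of a semisimple group, by moving the
tower itself. The use of a pair of primes is adapted from Khare, Larsen and
Ramakrishna \cite{KLR}. The return to characteristic zero is the method of
Ramakrishna \cite{Ra}, with local conditions taken from \cite{HR} and
\cite{FKP}.

We should be clear about what is not proved. The newforms which we construct
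will in general have irrational Fourier coefficients. We do not prove
Harris's conjecture for any prescribed elliptic curve, nor any of Conjectures
5.1, 5.7 and 5.8 of \cite{CFKSV}.

\section{The skew field of fractions.}

Throughout, $p\geq 5$. For a compact $p$-adic Lie group $P$, we write
$\La(P)$ and $\Om(P)$ for its completed group algebras over $\Zp$ and $\Fp$.
Suppose that $P$ is uniform of dimension $d$, and put $P_n=P^{p^{n-1}}$. Then
$\Om(P)$ is a local Noetherian domain, and its graded ring for the powers of
the maximal ideal is the symmetric algebra of $P/P_2$, a commutative
polynomial ring in $d$ variables \cite[Chapter 7]{DDMS}. The order function
of this filtration extends to a valuation, denoted by $\val$, on the skew
field of fractions of $\Om(P)$. A non-zero element of the skew field has a
{\it symbol}, which is a quotient of homogeneous polynomials. The rank of an
$\Om(P)$-module is its dimension after extension of scalars to the skew
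field. Estimates like the following go back to \cite{Ha}.

\begin{lem}\label{growth}
{\rm (i)} If $b\neq 0$ is in $\Om(P)$, the kernel of left multiplication by
$b$ on $\Fp[P/P_n]$ has dimension at most $\val(b)\,p^{(d-1)(n-1)}$.
{\rm (ii)} If $\cC$ is a bounded complex of finitely generated free right
$\Om(P)$-modules, then
\[
\dim H^i(\cC\otimes_{\Om(P)}\Fp[P/P_n])
=[P:P_n]\rank H^i(\cC)+O(p^{(d-1)n}).
\]
\end{lem}

\begin{proof}
The graded ring of $\Fp[P/P_n]$ is the quotient of the polynomial ring by the
$p^{n-1}$-th powers of the variables. Hence the graded module of the cokernel
of $b$ is spanned by the monomials which have all exponents less than
$p^{n-1}$, and are not divisible by the lexicographically leading monomial of
the symbol of $b$. Counting them gives (i). Next let $\Phi$ be a matrix over
$\Om(P)$ of rank $r$. Clearing denominators, we find matrices $\Phi_1,\Phi_2$
over $\Om(P)$ such that $\Phi_1\Phi\Phi_2=bI_r$ with $b\neq0$. By (i), the
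map defined by $\Phi$ over $\Fp[P/P_n]$ has $\Fp$-rank at least
$r[P:P_n]-O(p^{(d-1)n})$. The same estimate, for a matrix whose columns form
a basis of the kernel of $\Phi$ over the skew field, gives the opposite
inequality. Applying this to the differentials of $\cC$, we obtain (ii).
\end{proof}

Put $G=GL_2(\Zp)$. Let $C=1+p\Zp$ and $Z=\mu_{p-1}$, viewed as groups of
scalar matrices, and let $H$ be the group of elements of $G$ with determinant
in $\mu_{p-1}$. Then
\[
G=H\times C.
\]
The kernel $H_n$ of reduction modulo $p^n$ on $H$ is the principal congruence
subgroup of $SL_2(\Zp)$ of level $p^n$, and $\Delta=H/H_1$ is $GL_2(\Fp)$.
The group $H_1$ is uniform of dimension 3, and $H_n=H_1^{p^{n-1}}$. We put
\[
\Om=\Om(H_1),\qquad d_n=[H_1:H_n]=p^{3(n-1)},
\]
and write $D$ for the skew field of fractions of $\Om$. Let $\fg$ be
$\mathfrak{sl}_2(\Fp)$, with the adjoint action of $\Delta$ and the usual
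basis $\be,\bh,\bff$, where $\be$ is upper triangular. We identify
$H_n/H_{n+1}$ with $\fg$ by sending $1+p^nY$ to $Y$.

Let $V=\Fp^2$ be the standard representation of $\Delta$, with basis
$v_1,v_2$, and define
\[
M=V\otimes_{\Fp}\Om(H),\qquad M_D=M\otimes_\Om D .
\]
The group $H$ acts diagonally on the left of both modules, and on the right
by multiplication in the second factor. We have $M=\bigoplus_{\delta\in\Delta}
M_\delta$, where $M_\delta=V\otimes g\Om$ for any lifting $g$ of $\delta$,
and we write $u_\delta$ for the components of $u$. As $H_1$ acts trivially on
$V$, and $gD=Dg$, the module $M_D$ is a $(D,D)$-bimodule. We extend $\val$ to
$M_D$ by taking the minimum over coordinates. For a character
$\eta:Z\to\Fp^\times$, let $e_\eta$ be the corresponding central idempotent
of $\Om(H)$.

\begin{prop}\label{simple}
Let $U$ be a $(D,D)$-submodule of $M_D$ which is stable under both actions of
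$H$. If $Ue_\eta\neq0$, then $U$ contains $M_De_\eta$.
\end{prop}

\begin{proof}
The bimodule $M_De_\eta$ is the direct sum of the $V\otimes gDe_\eta$, where
$g$ runs over representatives of $H/ZH_1$. Each $gD$ is a simple bimodule,
and $gD$ is isomorphic to $g'D$ only if conjugation by $g^{-1}g'$ is an inner
automorphism of $D$. Inner automorphisms fix all symbols, because the graded
ring is commutative, whereas $H/ZH_1=PGL_2(\Fp)$ acts faithfully on $\fg$.
Thus the above summands are the isotypic components, and $Ue_\eta$ is the sum
of its intersections with them. Right multiplication by $H$ permutes these
intersections transitively. So the intersection $U_1$ with
$V\otimes De_\eta\simeq V\otimes D$ is non-zero, and we must show that it
cannot have dimension 1 as a right $D$-space.

Suppose that it has. It is stable under the maps
$v\otimes b\mapsto gv\otimes gbg^{-1}$ for $g$ in $H$. Hence it is not
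$v_1\otimes D$, and so it is spanned by $v_1\otimes z+v_2\otimes1$ for some
$z$ in $D$. Stability under left multiplication by $D$ shows that $z$ is
central in $D$. Taking
$g=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, we also find
\begin{equation}\label{shift}
gzg^{-1}=z-1,
\end{equation}
and in particular $z\neq0$. The set $I$ of all $b$ in $\Om$ with $zb\in\Om$
is a non-zero two-sided ideal. Now Theorem C of \cite{AWZ} states that, for
an open torsion-free subgroup $P$ of $SL_2(\Zp)$, every prime ideal of
$\Om(P)$ is zero or maximal. As $\Om$ is local and Noetherian, $I$ therefore
contains a power of the maximal ideal. Thus the symbol of $z$ becomes a
polynomial when multiplied by a high power of any one of the three variables,
and so is itself a polynomial. It follows that $\val(z-z_0)>0$ for some $z_0$
in $\Fp$. Since conjugation by $g$ preserves $\val$, this contradicts
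(\ref{shift}).
\end{proof}

Let $b\mapsto b^*$ be the anti-involution of $D$ induced by inversion on
$H_1$. We define a pairing $M\times M\to\Om$ by declaring distinct components
$M_\delta$ to be orthogonal, and putting
\[
[v\otimes gb,\,v'\otimes gb']=\det(v,v')\,b^*b'
\qquad(g\in H,\ b,b'\in\Om).
\]
It extends to a pairing on $M_D$ with values in $D$, and
\begin{equation}\label{sesq}
[ub,u'b']=b^*[u,u']b',\qquad [gu,gu']=\det(g)[u,u']
\qquad (b,b'\in D,\ g\in H).
\end{equation}
For $Y$ in $\fg$, let $a_Y$ be the operator which multiplies the
$\delta$-component of $\Om(H)$, or of $M$, by the upper right entry of
$\delta^{-1}Y\delta$. It is right $\Om$-linear, and
$ga_Yg^{-1}=a_{gYg^{-1}}$ for the left action of $g\in H$. Write $T$ for the
diagonal subgroup of $\Delta$, and put
\[
\beta(u,u')=\sum_{\delta\in T}[u_\delta,a_{\be}u'_\delta].
\]
Finally, let $t_j$ be the projection to $H$ of $\diag((1+p)^{p^j},1)$. It
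lies in $H_{j+1}$ and not in $H_{j+2}$, and $t_j-1=(t_0-1)^{p^j}$ has symbol
a non-zero multiple of $\bh^{p^j}$.

\begin{lem}\label{pole}
{\rm (i)} Let $u^{(j)}\to u$ and $u'^{(j)}\to u'$ be convergent sequences in
$M$, and assume that $\beta(u,u')\neq0$. Then, for all large $j$,
\[
\val\,[u^{(j)},(t_j-1)^{-1}a_{\be}u'^{(j)}]<0.
\]
{\rm (ii)} Let $B$ be an additive subgroup of $M\times M$, stable under the
left action of $t_0$, such that $\beta(u,u')=0$ for all $(u,u')$ in $B$. Then
$\beta(u,w')=0$ for all $(u,u')$ and $(w,w')$ in $B$.
\end{lem}

\begin{proof}
The group $H_{j+1}$ is central in $H_1$ modulo $H_{j+2}$, and the kernel of
$\Om\to\Fp[H_1/H_{j+2}]$ consists of elements of valuation at least
$p^{j+1}$. Hence, if $g$ lifts $\delta$ and $w\in M_\delta$,
\begin{equation}\label{central}
\val(t_jw-w\,g^{-1}t_jg)\geq p^{j+1}.
\end{equation}
Therefore $(t_j-1)^{-1}w$ and $w(g^{-1}t_jg-1)^{-1}$ differ by an element of
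valuation at least $p^{j+1}-2p^j>0$.

Let $T'$ be the normalizer of $T$, which we lift to the group of monomial
matrices in $H$ with non-zero entries in $\mu_{p-1}$. Elements of $T$ commute
with $t_j$, and the other elements of $T'$ invert it. Choose
$g_1=1,g_2,\dots,g_k$ in $H$ representing the cosets $T'\backslash\Delta$.
Using the identity $(t^{-1}-1)^{-1}=-1-(t-1)^{-1}$, we see that the element
in (i) differs by an element of valuation $\geq0$ from
\begin{equation}\label{partial}
\sum_{i=1}^k\beta_i(u^{(j)},u'^{(j)})\,(g_i^{-1}t_jg_i-1)^{-1},
\qquad
\beta_i(u,u')=\sum_{\delta\in T'g_i}\pm[u_\delta,a_{\be}u'_\delta],
\end{equation}
the sign being $+$ exactly on $Tg_i$. If $\delta$ is in $T'$ and not in $T$,
then $\delta^{-1}\be\delta$ is a multiple of $\bff$, and $a_{\be}$ vanishes on
$M_\delta$. Thus $\beta_1=\beta$, and the minimum $l$ of the
$\val\beta_i(u,u')$ is finite. Let $J$ be the set of $i$ attaining the
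minimum, and let $\bar\beta_i$ $(i\in J)$ be the symbol of $\beta_i(u,u')$, a
polynomial of degree $l$. For large $j$, neither $l$, $J$ nor the
$\bar\beta_i$ changes when $(u,u')$ is replaced by $(u^{(j)},u'^{(j)})$. Up to
a non-zero constant, the part of degree $l-p^j$ of the sum in (\ref{partial})
is then
\[
\sum_{i\in J}\bar\beta_i\,/\,(g_i^{-1}\bh g_i)^{p^j}.
\]
The linear forms $g_i^{-1}\bh g_i$ are pairwise non-proportional. Once
$p^j>l$, each summand has a pole which no other summand has, and so the sum
is non-zero. Hence (\ref{partial}) has valuation $l-p^j<0$, proving (i).

In the situation of (ii), additivity gives $\beta(u,w')+\beta(w,u')=0$. We
may replace $(w,w')$ here by $(t_jw,t_jw')$. By (\ref{central}) for $\delta$
in $T$, and (\ref{sesq}), the element
$\beta(u,w')t_j+t_j^{-1}\beta(w,u')$ then has valuation at least $p^{j+1}$.
Since $t_j$ is central in $\Om$ to the same precision, so has
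$\beta(u,w')(t_j-t_j^{-1})$. Thus $\val\beta(u,w')\geq p^{j+1}-p^j$ for all
$j$, and (ii) follows.
\end{proof}

\section{Residual Selmer groups.}

Let $\chi$ be the $p$-adic cyclotomic character, and write $G_v$ for a
decomposition group at a prime $v$. For a finite set $S$ of primes containing
$p$, let $G_S$ be the Galois group over $\Q$ of the maximal extension $\Q_S$
unramified outside $S$ and infinity.

\bigskip

{\bf Definition.} $\cN$ is the set of homomorphisms
$\rho:\Gal(\bar\Q/\Q)\to G$, with determinant $\chi$ and surjective reduction
$\bar\rho$ modulo $p$, which are attached to a newform of weight two, trivial
character and squarefree level prime to $p$, and to an embedding of its
coefficient field in $\Qp$ for which it is ordinary.

\bigskip

Fix $\rho$ in $\cN$, and let $S=S(\rho)$ consist of $p$ and the primes
dividing the level. Since $p\geq5$, the image of $\rho$ is $G$
\cite[Chapter IV, 3.4]{Se}. At $v\neq p$ in $S$, the representation $\rho$ is
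a non-split extension of two distinct unramified characters, and the image of
inertia is infinite and unipotent. At $p$, it has an unramified quotient of
rank one. In both cases $\rho(G_v)$ has infinite projection to $H$. We let
the Galois group act on $V$ through $\bar\rho$, and on $M$ and on
\[
W_n=\Fp[H/H_n]
\]
through the projection of $\rho$ to $H$. Let $V^+$ be the unique line in $V$
on which inertia at $p$ acts by $\chi$, and put $V^-=V/V^+$. We fix a
primitive $p$-th root of unity $\zeta$, and use it to identify $\mu_p$ with
$\Fp$ as a group. The determinant then identifies $V$ with $\Hom(V,\mu_p)$,
and $V^+$ is its own annihilator.

For a compact $\Fp[G_S]$-module $W$, define
\begin{align*}
\Sel_S(W)&=\Ker\bigl(H^1(G_S,V\otimes W)\to H^1(G_p,V^-\otimes W)\bigr),\\
\cC_S(W)&=\mathrm{Cone}\bigl(R\Gamma(G_S,V\otimes W)\to
R\Gamma(G_p,V^-\otimes W)\bigr)[-1].
\end{align*}
We use the same notation for larger sets $S$. There is an exact sequence
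\begin{equation}\label{ext}
H^0(G_S,V\otimes W)\to H^0(G_p,V^-\otimes W)\to H^1(\cC_S(W))
\to\Sel_S(W)\to0 .
\end{equation}
When $W$ is finite, put $s_S(W)=\dim H^1(\cC_S(W))$. An exact sequence
$0\to W'\to W\to W''\to0$ gives a connecting map
$\partial:H^1(\cC_S(W''))\to H^2(\cC_S(W'))$, and
\begin{equation}\label{subadd}
s_S(W)\leq s_S(W')+s_S(W'')-\rank\partial .
\end{equation}
If $S'$ contains $S$, it is clear from (\ref{ext}) that
\begin{equation}\label{enlarge}
s_S(W)\leq s_{S'}(W)\leq s_S(W)+\sum_{v\in S'\setminus S}
\dim H^1(G_v,V\otimes W).
\end{equation}

\begin{lem}\label{local}
Let $v$ be a prime such that the projection of $\rho(G_v)$ to $H$ contains an
element of $H_j\setminus H_{j+1}$, where $j\geq1$. If $v\neq p$, all the
groups $H^i(G_v,V\otimes W_n)$ have dimension $O(p^{2n})$. If $v=p$, the same
holds for $i=0,2$, and also with $V^+$ or $V^-$ in place of $V$. The implied
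constants depend only on $p$ and $j$.
\end{lem}

\begin{proof}
For $n\geq j$, the given element acts trivially on $V$, and its orbits on
$H/H_n$ have length $p^{n-j}$. This bounds $H^0$. As $W_n$ is self-dual, the
other assertions follow from local duality and the local Euler characteristic
formula.
\end{proof}

The module $M$ is free of finite rank as a right $\Om$-module. By
\cite[Proposition 1.6.5]{FK}, the cohomology of $G_S$ or $G_v$ with
coefficients in such a module is computed by a bounded complex of finitely
generated projective, hence free, $\Om$-modules, whose formation commutes
with change of coefficient ring. The same is then true of $\cC_S(\Om(H))$ and
of its direct summands $\cC_S(\Om(H)e_\eta)$. Since some element of $G_p$
acts on $M$ as a non-trivial element of $H_1$, the second term of (\ref{ext})
vanishes for $W=\Om(H)$. Thus
\[
N=\Sel_S(\Om(H))=H^1(\cC_S(\Om(H))).
\]
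This is a right $\Om(H)$-module. Let $N^0$ be its submodule of classes which
are trivial on $G_v$ for every $v\neq p$ in $S$.

\bigskip

{\bf Definition.} $r(\rho)$ is the $\Om$-rank of $N$.

\begin{lem}\label{rank}
{\rm (i)} We have $r(\rho)d_n\leq s_S(W_n)\leq r(\rho)d_n+O(p^{2n})$.
{\rm (ii)} For each $\eta$, the modules $Ne_\eta$, $N^0e_\eta$ and
$N^0e_{\eta^{-1}}$ have the same rank.
\end{lem}

\begin{proof}
Lemma \ref{growth} gives $s_S(W_n)=r(\rho)d_n+O(p^{2n})$. Since $H_n/H_{n+1}$
is a $p$-group, $W_{n+1}$ is a successive extension of $p^3$ copies of $W_n$.
By (\ref{subadd}), the sequence $s_S(W_n)/d_n$ is non-increasing, and (i)
follows. By Lemmas \ref{growth} and \ref{local}, $H^1(G_v,M)$ has rank zero
for $v\neq p$ in $S$. Hence $N/N^0$ has rank zero.

Put $W=W_ne_\eta$, whose dual is $W'=W_ne_{\eta^{-1}}$. We apply the formula
of Greenberg and Wiles \cite[8.7.9]{NSW}, ignoring terms which are
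$O(p^{2n})$ by Lemma \ref{local}. The dual Selmer group of $\Sel_S(W)$
consists of the classes in $\Sel_S(W')$ which are trivial at all $v\neq p$ in
$S$, and so it has the dimension of $\Sel_S(W')$. The local condition at $p$
is the image of $H^1(G_p,V^+\otimes W)$, and contributes $\dim W$. Complex
conjugation has eigenvalues $1$ and $-1$ on $V$, so the infinite place
contributes $-\dim W$. Hence $s_S(W)=s_S(W')+O(p^{2n})$, and Lemma
\ref{growth} shows that $Ne_\eta$ and $Ne_{\eta^{-1}}$ have the same rank.
\end{proof}

Let $L$ be the field cut out by $\bar\rho$, and put $\fg^*=\Hom(\fg,\mu_p)$.
The classes in the finite groups $H^1(G_S,\fg)$ and $H^1(G_S,\fg^*)$ become
homomorphisms over $L$. Let $L'$ be the fixed field of the intersection of
their kernels. It is a finite Galois extension of $\Q$ containing $L$. The
following proposition is the goal of this section.

\begin{prop}\label{frob}
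Assume that $r(\rho)>0$. Then there exist cocycles $x,y:G_S\to M$
representing classes in $N^0$, an integer $j\geq 0$, and an element $\varphi$
of $G_S$ fixing $L'$, such that $\rho(\varphi)=\diag((1+p)^{p^j},1)$ and
\begin{equation}\label{negative}
\val\,[y(\varphi),(t_j-1)^{-1}a_{\be}x(\varphi)]<0 .
\end{equation}
\end{prop}

\begin{proof}
Let $\Pi$ be the group of elements of $G_S$ which lie in $\Ker\rho$ and fix
$L'$. It is normal in $G_S$ and has finite index in $\Ker\rho$. A cocycle
$x:G_S\to M$ restricts to a homomorphism on $\Ker\rho$, which depends only on
its class, and satisfies
\begin{equation}\label{conj}
x(\gamma\sigma\gamma^{-1})=\gamma x(\sigma)
\qquad(\gamma\in G_S,\ \sigma\in\Ker\rho).
\end{equation}
So the compact groups $x(\Ker\rho)$ and $x(\Pi)$ are left $\Om$-submodules of
$M$. As $H_1$ is a Poincar\'e group of dimension 3, and $M$ is a free left
$\Om$-module, we have $H^i(H_1,M)=0$ for $i=0,1$, whence $H^1(G,M)=0$. If the
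class of $x$ is non-zero, $x(\Ker\rho)$ is therefore non-zero. It is then
infinite, and so $x(\Pi)\neq0$.

Let $U$ be the right $D$-subspace of $M_D$ spanned by the $x(\sigma)$, for
$x$ in $N^0$ and $\sigma$ in $\Pi$. It is stable under both actions of $H$,
and under left multiplication by $\Om$. A non-zero element of $\Om$ acts
injectively on this finite dimensional space, hence bijectively, so that $U$
is a $(D,D)$-submodule. By Lemma \ref{rank}, there is an $\eta$ for which
$N^0e_\eta$ and $N^0e_{\eta^{-1}}$ are both non-zero. By Proposition
\ref{simple}, $U$ contains $M_De_\eta$ and $M_De_{\eta^{-1}}$. Now
\[
\beta(v_1\otimes e_{\eta^{-1}},\,v_2\otimes e_\eta)=(p-1)^{-1}\neq0 .
\]
By (\ref{sesq}), we can thus find $x,y$ in $N^0$ and $\sigma_1,\sigma_2$ in
$\Pi$ with $\beta(y(\sigma_1),x(\sigma_2))\neq0$. In view of (\ref{conj}),
Lemma \ref{pole}(ii) applies to the group of pairs $(y(\sigma),x(\sigma))$.
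It provides a single $\sigma$ in $\Pi$ with $\beta(y(\sigma),x(\sigma))\neq0$.

Choose $\gamma$ in $G_S$ generating a pro-$p$ subgroup, with
$\rho(\gamma)=\diag(1+p,1)$. Then $\gamma^{p^j}$ tends to 1. For large $j$,
the element $\varphi=\sigma\gamma^{p^j}$ fixes $L'$, and it satisfies
(\ref{negative}) by Lemma \ref{pole}(i).
\end{proof}

\section{Auxiliary primes.}

In this section we assume that $r(\rho)>0$, and fix $x,y,j,\varphi$ as in
Proposition \ref{frob}. We write $t=t_j$. Let $m\geq j+2$ be an integer. All
implied constants will be independent of $m$, and of the auxiliary primes,
which depend on $m$. Put
\[
R=\Fp[H_1/H_m],\qquad M_m=M\otimes_\Om R=V\otimes W_m .
\]
We choose a finite Galois extension $L''$ of $\Q$ in $\Q_S$, containing $L'$,
such that $\rho$ modulo $p^{m+1}$, and the images of $x$ and $y$ in $M_m$,
factor through $\Gal(L''/\Q)$.

\bigskip

{\bf Definition.} A {\it marked prime} is a prime $\ell\notin S$, together
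with a decomposition group $G_\ell$, an arithmetic Frobenius element
$\varphi_\ell$ in it which agrees with $\varphi$ on $L''$, and an element
$\tau_\ell$ of the inertia group with
$\tau_\ell(\ell^{1/p})=\zeta\ell^{1/p}$.

\bigskip

A marked prime splits completely in $L'$, and $\ell-1$ has $p$-adic valuation
$j+1$. Suppose we are given two unramified $\Fp[G_\ell]$-modules and an
equivariant pairing between them with values in $\mu_p$. If $\xi$ is an
unramified cocycle in the first, and $\xi'$ is any cocycle in the second,
then
\begin{equation}\label{tame}
\inv_\ell(\xi\cup\xi')=\pm\langle\xi(\varphi_\ell),\xi'(\tau_\ell)\rangle
\end{equation}
in $\Fp$, with a universal sign. Indeed, $\xi'(\tau_\ell)$ is fixed by
$G_\ell$, and up to an unramified cocycle $\xi'$ is its product with the
Kummer character of $\ell$. So (\ref{tame}) is the usual formula for the cup
product of an unramified character with a uniformizer.

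\begin{lem}\label{double}
There exist distinct marked primes $\ell_1,\ell_2$, and a cocycle $c$ with
values in $\fg$, unramified outside $S_1=S\cup\{\ell_1,\ell_2\}$, such that
$c$ is a coboundary on $G_v$ for all $v$ in $S$, and
\begin{equation}\label{cvalues}
c(\varphi_{\ell_i})=0,\qquad c(\tau_{\ell_i})=\be\qquad(i=1,2).
\end{equation}
\end{lem}

\begin{proof}
Fix a basis $\phi_1,\phi_2,\phi_3$ of $\fg^*$, and let $\ell$ be a marked
prime. All classes in $H^1(G_S,\fg)$ and $H^1(G_S,\fg^*)$ vanish on $G_\ell$.
By Poitou--Tate duality, there are therefore cocycles $c_\ell$ in $\fg$ and
$c^*_{\ell,1},c^*_{\ell,2},c^*_{\ell,3}$ in $\fg^*$, unramified outside
$S\cup\{\ell\}$ and locally trivial at $S$, with
$c_\ell(\tau_\ell)=\be$ and $c^*_{\ell,i}(\tau_\ell)=\phi_i$. For another
marked prime $\ell'$, global reciprocity and (\ref{tame}) give
\begin{equation}\label{cross}
\langle c_{\ell'}(\varphi_\ell),\phi_i\rangle
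=\pm\langle\be,c^*_{\ell,i}(\varphi_{\ell'})\rangle ,
\end{equation}
again with a universal sign. Put $Y_\ell=c_\ell(\varphi_\ell)$.

We claim that there is an infinite sequence of distinct marked primes such
that, whenever $\ell$ precedes $\ell'$,
\begin{equation}\label{link}
c_\ell(\varphi_{\ell'})=c_{\ell'}(\varphi_\ell)=-Y_\ell .
\end{equation}
Suppose that $k\geq0$ primes have been chosen. Their cocycles $c_\ell$ and
$c^*_{\ell,i}$ define a homomorphism
\[
\Gal(\bar\Q/L'')\to(\fg\oplus\fg^*\oplus\fg^*\oplus\fg^*)^k ,
\]
whose image is a Galois submodule. It sends $\tau_\ell$ to the vector with
$(\be,\phi_1,\phi_2,\phi_3)$ in the place belonging to $\ell$, and zero
elsewhere. Since $\fg$ and $\fg^*$ are absolutely irreducible and not
isomorphic, $\Fp[\Delta]$ maps onto $\End(\fg)\times\End(\fg^*)$. Hence the
homomorphism is surjective. By the Chebotarev theorem, we can find a new
marked prime $\ell'$ with arbitrarily prescribed values of all the
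$c_\ell(\varphi_{\ell'})$ and $c^*_{\ell,i}(\varphi_{\ell'})$. By
(\ref{cross}), we can therefore arrange (\ref{link}).

As $\fg$ is finite, two primes $\ell_1,\ell_2$ of the sequence have
$Y_{\ell_1}=Y_{\ell_2}$. Then $c=c_{\ell_1}+c_{\ell_2}$ has the required
properties.
\end{proof}

Fix such a $c$. Let $W_c$ be the extension of $W_m$ by $W_m$ with underlying
space $W_m\oplus W_m$ and Galois action
\[
\sigma(w,w')=(\sigma w,\ \sigma w'+a_{c(\sigma)}\sigma w),
\]
and let $\partial_c:H^1(\cC_{S_1}(W_m))\to H^2(\cC_{S_1}(W_m))$ be its
connecting map. It is in the next proposition that the pole is used.

\begin{prop}\label{bock}
We have $\rank\partial_c\geq d_m-O(p^{2m})$.
\end{prop}

\begin{proof}
Each $\lambda$ in $R$ gives a class $x\lambda$ in $H^1(\cC_{S_1}(W_m))$. Let
$\lambda_1,\dots,\lambda_k$ be an $\Fp$-basis of the space of those $\lambda$
with $\partial_c(x\lambda)=0$. As $\dim R=d_m$, we must show that
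$k=O(p^{2m})$. From now on $\lambda$ denotes the row vector
$(\lambda_1,\dots,\lambda_k)$.

Each $x\lambda_i$ lifts to $\Sel_{S_1}(W_c)$. Collecting the second
components of these liftings, we obtain a cochain $x':G_{S_1}\to M_m^k$ with
\begin{equation}\label{cochain}
x'(\sigma\sigma')=x'(\sigma)+\sigma x'(\sigma')
+a_{c(\sigma)}\sigma x(\sigma')\lambda .
\end{equation}
Let $B$ be the left $R$-module $R^k/R\lambda$. By (\ref{cochain}), the image
$\xi$ of $x'$ in $M_m\otimes_RB=M_m^k/M_m\lambda$ is a cocycle. By
(\ref{sesq}), our pairing induces a Galois equivariant pairing
\[
M_m\times(M_m\otimes_RB)\to\mu_p\otimes B,
\]
where the action on $B$ is trivial. The local invariants of $y\cup\xi$ are
elements of $B$ with sum zero. We now compute them.

They vanish outside $S_1$, and also at the primes $v\neq p$ of $S$, where $y$
is trivial. On $G_p$ we can write $c(\sigma)=\sigma Y-Y$ with $Y$ in $\fg$.
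Then $(w,w')\mapsto w'+a_Yw$ is a $G_p$-homomorphism from $W_c$ to $W_m$.
Thus $x'+a_Yx\lambda$ is a cocycle on $G_p$, whose class dies on projecting
$V$ to $V^-$, and whose image in $M_m\otimes_RB$ is $\xi$. So both $y$ and
$\xi$ come, at $p$, from the submodules defined by $V^+$. These are
orthogonal, and the invariant at $p$ is zero. By (\ref{tame}), we conclude
that
\begin{equation}\label{recip}
[y(\varphi),x'(\tau_{\ell_1})]+[y(\varphi),x'(\tau_{\ell_2})]=\omega\lambda
\quad\text{in }R^k,\text{ for some }\omega\in\Om .
\end{equation}

Let $\ell$ be $\ell_1$ or $\ell_2$. The cocycle $(x\lambda,x')$ is tamely
ramified at $\ell$, and $\varphi_\ell\tau_\ell=\tau_\ell^{\ell}\varphi_\ell$
in the tame quotient. We evaluate $x'$ on both sides by (\ref{cochain}),
using (\ref{cvalues}) and the facts that $x(\tau_\ell)=0$,
$\ell\equiv1\bmod p$, and $\varphi_\ell$ acts on $M_m$ as $t$. The result is
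\begin{equation}\label{ram}
(t-1)x'(\tau_\ell)=a_{\be}x(\varphi)\lambda .
\end{equation}

Choose $u$ in $M$ and $\nu\neq0$ in $\Om$ with $(t^{-1}-1)u=y(\varphi)\nu$,
and put $b=[u,a_{\be}x(\varphi)]\in\Om$. These choices are independent of
$m$. By (\ref{sesq}),
\[
\nu^*[y(\varphi),u']=[u,(t-1)u']
\]
for $u'$ in $M_D$ or in $M_m$. Taking $u'=(t-1)^{-1}a_{\be}x(\varphi)$, we
see from (\ref{negative}) that $\val(b)<\val(\nu)$. On the other hand, if we
multiply (\ref{recip}) on the left by $\nu^*$ and use (\ref{ram}), we obtain
\[
(2b-\nu^*\omega)\lambda=0 .
\]
Whatever $\omega$ may be, $2b-\nu^*\omega$ has valuation $\val(b)$. Hence
$k\leq\val(b)p^{2(m-1)}$ by Lemma \ref{growth}(i), as required.
\end{proof}

The homomorphism
\[
\rho_c=(1+p^mc)\rho\ \bmod p^{m+1}
\]
has determinant $\chi$ and image $GL_2(\Z/p^{m+1})$. We next lift it to a
member of $\cN$. The method is that of \cite{Ra} and \cite{KLR}, but we give
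the argument because we need to control the additional primes.

\begin{prop}\label{lift}
For all large $m$, there exists $\rho'$ in $\cN$ which reduces to $\rho_c$
modulo $p^{m+1}$, and satisfies $S\subset S(\rho')\subset S_1\cup Q$. Here
$Q$ is a set of at most $\dim H^1(G_S,\fg)+2$ primes, and for each $q$ in $Q$
the projection of $\rho'(G_q)$ to $H$ meets $H_1\setminus H_2$.
\end{prop}

\begin{proof}
By a {\it local condition} at $v$ we shall mean a compact set $\cD_v$ of
liftings $G_v\to G$ of $\bar\rho|G_v$ with determinant $\chi$, one of which
lifts $\rho_c|G_v$, together with a space $Z_v$ of cocycles $G_v\to\fg$
containing the coboundaries, with the following property. If
$\theta\in\cD_v$, $z\in Z_v$ and $k\geq m+1$, then $(1+p^kz)\theta$ is
congruent modulo $p^{k+1}$ to a member of $\cD_v$. We first construct local
conditions with $\dim Z_p=4$, and $\dim Z_v=3$ for $v\neq p$.

Let $v$ be in $S$; here we follow \cite[\S 4]{FKP}. We view a representation
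of $G_v$ as a tuple of matrices, by evaluating it on a finite set of
topological generators. If $v\neq p$, the centralizer of $\rho(G_v)$ consists
of scalars, so that the conjugates of $\rho|G_v$ form a $p$-adic submanifold
of dimension 3. If $v=p$, the crystalline liftings with determinant $\chi$
and the Hodge--Tate weights of $\rho$ form a submanifold of dimension 4
\cite[Theorem 3.3.8]{Ki1}. In either case, the integral tangent vectors at
$\rho|G_v$ form a direct summand of the lattice of integral tuples. Their
reductions define a space $Z_v$ of cocycles of the stated dimension,
containing the coboundaries. In a small ball around $\rho|G_v$, the manifold
is the graph of a function on this direct summand which contracts distances
by a factor of at least $p$. We take $\cD_v$ to be this piece of the
manifold. For large $m$ it has the required property, and it contains a
lifting of $\rho_c|G_v$ because $c$ is a coboundary on $G_v$.

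Next let $v$ be $\ell_1$ or $\ell_2$, or else a prime outside $S_1$ which is
a primitive root modulo $p^2$ and has a Frobenius element $\varphi_v$ with
$\rho_c(\varphi_v)=\diag(v,1)$. We call the primes of this last kind {\it
nice}, and for them we let $\tau_v$ generate the pro-$p$ quotient of inertia.
Take $\cD_v$ to be the set of conjugates under $1+pM_2(\Zp)$ of the tame
representations
\[
\varphi_v\mapsto\begin{pmatrix}v&0\\0&1\end{pmatrix},\qquad
\tau_v\mapsto\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}
\qquad(\alpha\in p^m\Zp).
\]
It contains a lifting of $\rho_c|G_v$. Replacing $\alpha$ by $\alpha+p^k$
realizes the cocycle $z_0$ with $z_0(\varphi_v)=0$ and $z_0(\tau_v)=\be$. For
nice $v$, let $Z_v$ be spanned by $z_0$ and the two-dimensional space of
coboundaries. For $v=\ell_i$ the coboundaries vanish. However, as in
\cite{HR}, conjugation by $1+p^{k-j-1}Y$ realizes the unramified cocycle
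whose value at $\varphi_v$ is a fixed non-zero multiple of $Y\bh-\bh Y$; this
uses $m\geq j+2$. So we let $Z_v$ be spanned by $z_0$ and the unramified
cocycles with values $\be$ and $\bff$ at $\varphi_v$.

For a finite set $Q$ of nice primes, let $\Sigma_Q$ be the subgroup of
$H^1(G_{S_1\cup Q},\fg)$ cut out by the $Z_v$, and let $\Sigma_Q^*$ be the
dual Selmer group. The image of $Z_v$ in $H^1(G_v,\fg)$ has dimension
$\dim H^0(G_v,\fg)+\dim Z_v-3$, and complex conjugation fixes a line in
$\fg$. Hence $\dim\Sigma_Q=\dim\Sigma_Q^*$ by \cite[8.7.9]{NSW}. For $Q$
empty, this dimension is at most $\dim H^1(G_S,\fg)+2$.

Suppose that $\psi\in\Sigma_Q$ and $\psi^*\in\Sigma_Q^*$ are non-zero. The
first cohomology of $GL_2(\Z/p^{m+1})$ vanishes for both $\fg$ and $\fg^*$.
For $\fg^*$, this is because $Z$ acts non-trivially. For $\fg$, one sees on a
Borel subgroup that $H^1(\Delta,\fg)=0$; and the equivariant homomorphisms
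from the congruence subgroup to $\fg$ form a line, on which the transgression
is non-zero because $H/H_2\to\Delta$ does not split. Thus $(\psi,\psi^*)$
maps $\Ker\rho_c$ onto $\fg\oplus\fg^*$. By the Chebotarev theorem, there is
a new nice prime $q$ at which both classes are locally non-trivial. Now
$H^1(G_q,\fg)$ modulo its unramified subgroup is a line, and it pairs
non-trivially with $\psi^*$. By reciprocity, every class in
$\Sigma_{Q\cup\{q\}}$ is unramified at $q$, and hence trivial there. So
$\Sigma_{Q\cup\{q\}}$ is a subgroup of $\Sigma_Q$ not containing $\psi$.
Repeating this, we reach a set $Q$ of the permitted size with
$\Sigma_Q=\Sigma_Q^*=0$.

By Poitou--Tate duality, $H^2(G_{S_1\cup Q},\fg)$ now injects into the sum of
the local groups $H^2(G_v,\fg)$, and $H^1(G_{S_1\cup Q},\fg)$ maps onto the
sum of the quotients of the $H^1(G_v,\fg)$ by the images of the $Z_v$.
Suppose we have a lifting of $\rho_c$ modulo $p^k$ with determinant $\chi$,
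whose restriction to each $G_v$ comes from $\cD_v$. By the first fact it
lifts modulo $p^{k+1}$. By the second, the lifting can be adjusted so that it
again comes from $\cD_v$ at each $v$. In the limit we obtain
$\rho':G_{S_1\cup Q}\to G$ with $\rho'|G_v\in\cD_v$ for all $v$ in
$S_1\cup Q$.

The representation $\rho'$ is Barsotti--Tate at $p$ and has determinant
$\chi$, and its reduction is modular and absolutely irreducible over
$\Q(\mu_p)$. By the main theorem of \cite{Ki2}, it comes from a newform of
weight two. By local-global compatibility, this form has trivial character
and squarefree level prime to $p$, divisible by every $v\neq p$ in $S$. It is
ordinary because $\bar\rho|G_p$ is reducible. Finally, for $q$ in $Q$, the
projection of $\rho'(\varphi_q^{p-1})$ lies in $H_1\setminus H_2$.
\end{proof}

\section{The main theorem.}

We can now carry out the descent.

\begin{prop}\label{descent}
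Let $\rho_0\in\cN$, and let $m_0\geq1$. Then there exists $\rho$ in $\cN$
with $\rho\equiv\rho_0\bmod p^{m_0}$, $S(\rho)\supset S(\rho_0)$, and
$r(\rho)=0$.
\end{prop}

\begin{proof}
It suffices to show that, if $r=r(\rho)>0$ and $m$ is large, then the
representation $\rho'$ of Proposition \ref{lift} has $r(\rho')<r$. Let
$W'_{m+1}$ denote $\Fp[H/H_{m+1}]$ with the Galois action given by $\rho'$.

Write $\Fp[\varepsilon]$ for the dual numbers, and let $\fg=H_m/H_{m+1}$ act
on it by $1+Y_{12}\varepsilon$, where $Y_{12}$ is the upper right entry of
$Y$. This is a quotient of the regular representation of $H_m/H_{m+1}$.
Inducing to $H$, we obtain a quotient of $\Fp[H/H_{m+1}]$ which is an
extension of $\Fp[H/H_m]$ by itself, and on which $1+p^mY$ acts as
$1+\varepsilon a_Y$. The kernel is a successive extension of $p^3-2$ copies
of $\Fp[H/H_m]$. Using $\rho$ and $\rho'$, we thus get two extensions of the
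Galois module $W_m$ by itself, whose Baer difference is $W_c$. Their
connecting maps $\partial$ and $\partial'$ for the complexes $\cC_{S_1}$
therefore satisfy $\partial'-\partial=\partial_c$. By (\ref{subadd}),
\begin{align}
s_{S_1}(W_{m+1})&\leq p^3s_{S_1}(W_m)-\rank\partial,\label{one}\\
s_{S_1}(W'_{m+1})&\leq p^3s_{S_1}(W_m)-\rank\partial'.\label{two}
\end{align}

The projection of $\rho(\varphi_{\ell_i})$ lies in
$H_{j+1}\setminus H_{j+2}$. So (\ref{enlarge}) and Lemmas \ref{local} and
\ref{rank} give
\[
s_{S_1}(W_m)\leq rd_m+O(p^{2m}),\qquad s_{S_1}(W_{m+1})\geq rd_{m+1}.
\]
Thus $\rank\partial=O(p^{2m})$ by (\ref{one}), and Proposition \ref{bock}
shows that $\rank\partial'\geq d_m-O(p^{2m})$. We insert this in (\ref{two}).
Adding the boundedly many primes of $Q$ costs only $O(p^{2m})$, by
(\ref{enlarge}) and Lemma \ref{local} for $\rho'$. Hence Lemma \ref{rank}(i)
for $\rho'$ gives
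\[
r(\rho')d_{m+1}\leq s_{S_1\cup Q}(W'_{m+1})\leq rd_{m+1}-d_m+O(p^{2m}).
\]
As $d_m=p^{3(m-1)}$, we have $r(\rho')<r$ for large $m$.
\end{proof}

It remains to translate this into a statement about classical Selmer groups.
Let $\rho$ be in $\cN$, and let $A$ be $(\Qp/\Zp)^2$ with the action of
$\rho$. It is the $\mathfrak p$-primary torsion subgroup of an abelian
variety attached to the newform, where $\mathfrak p$ is the chosen prime of
the coefficient field. Let $A^-$ be its unramified quotient at $p$. For an
algebraic extension $K$ of $\Q$, we write $\cS(\rho/K)\subset H^1(K,A)$ for
the $\mathfrak p$-primary Selmer group of this abelian variety, and
$X(\rho/K)$ for its Pontrjagin dual. Let $F_\infty$ and $F_n$ be the fields
cut out by $\rho$ and by $\rho$ modulo $p^n$, and let $K_\infty$ and $K_n$ be
the fixed fields of $C$ and $H_n\times C$. Thus $F_1=K_1=L$, and
\[
G=\Gal(F_\infty/\Q),\qquad
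H=\Gal(F_\infty/\Q^{\cyc})\simeq\Gal(K_\infty/\Q),
\]
where $\Q^{\cyc}$ is the cyclotomic $\Zp$-extension. The fields attached to
$\rho'$ are denoted by $F'_\infty$ and $F'_n$.

\begin{thm}\label{main}
Assume that $p\geq5$. Let $\rho_0\in\cN$, and let $m_0\geq1$. Then there
exists $\rho$ in $\cN$, congruent to $\rho_0$ modulo $p^{m_0}$, with the
following properties.

{\rm (i)} $X(\rho/K_\infty)$ is a torsion $\La(H)$-module with
$\mu$-invariant zero, and
\[
\dim\cS(\rho/K_n)[p]=O(p^{2n}).
\]

{\rm (ii)} There is an integer $m$ such that, for every $\rho'$ in $\cN$ with
$\rho'\equiv\rho\bmod p^m$, the $\La(G)$-module $X(\rho'/F'_\infty)$ is
torsion and has no $p$-torsion.
\end{thm}

We need two further lemmas, in which $\rho$ is any member of $\cN$ and
$S=S(\rho)$. For $L\subset K\subset\Q_S$, let $\cR(K)$ be the group of
homomorphisms $\Gal(\Q_S/K)\to V$ whose projection to the quotient $V^-$
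belonging to a prime above $p$ is unramified at that prime, for all such
primes. A Kummer class at a prime above $p$ has unramified image in the
cohomology of $A^-$, and inertia acts trivially on $A^-$. It follows that
\begin{equation}\label{cover}
\cS(\rho/K)[p]\ \text{ is contained in the image of }\ \cR(K)\to H^1(K,A).
\end{equation}

\begin{lem}\label{control}
Let $(L_n)$ be the tower $(K_n)$ or the tower $(F_n)$, let $L_\infty$ be its
union, and put $d=3$ or $d=4$ accordingly. Then both $\cR(L_n)$ and
$\cR(L_\infty)^{\Gal(L_\infty/L_n)}$ have dimension at most
\[
s_S(\Fp[\Gal(L_n/\Q)])+O(p^{(d-1)n}).
\]
\end{lem}

\begin{proof}
The group $P=\Gal(L_\infty/L)$ is uniform of dimension $d$, and
$P_n=\Gal(L_\infty/L_n)$. Let $\cR_n$ be the group of homomorphisms
$\Gal(\Q_S/L_n)\to V$ whose restriction lies in $\cR(L_\infty)$. It contains
$\cR(L_n)$. The cokernel of $\cR_n\to\cR(L_\infty)^{P_n}$ embeds in
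$H^2(P_n,V)$, which has bounded dimension. At a prime above $p$, the
projection to $V^-$ of an element of $\cR_n$ factors through the Galois group
of the maximal unramified extension of the local tower, and this group needs
at most $d+1$ generators. There are $O(p^{(d-1)n})$ primes of $L_n$ above
$p$, since the decomposition group is infinite. Finally, by Shapiro's lemma,
the elements of $\cR_n$ for which all these projections vanish form
$\Sel_S(\Fp[\Gal(L_n/\Q)])$.
\end{proof}

We recall that a finitely generated $\Om(P)$-module of rank $r$ has
$P_n$-coinvariants of dimension at least $r[P:P_n]$, by Nakayama's lemma.
Also, a finitely generated $\La(P)$-module $X$ is torsion with $\mu=0$ if
$X/pX$ has rank zero.

\begin{lem}\label{notorsion}
Assume that $\limsup_n s_S(\Fp[\Gal(F_n/\Q)])/[F_n:L]<1$. Then
$X(\rho/F_\infty)$ is a torsion $\La(G)$-module with no $p$-torsion.
\end{lem}

\begin{proof}
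Put $P=\Gal(F_\infty/L)$. Ranks are integers, so Lemma \ref{control} shows
that the dual of $\cR(F_\infty)$ has $\Om(P)$-rank zero. By (\ref{cover}),
$X(\rho/F_\infty)$ is torsion. Lemma \ref{growth}(ii) likewise shows that
$\Sel_S(\Om(G))$ has rank zero. As in the proof of Proposition \ref{frob},
this module embeds in the torsion-free module
$\Hom(\Ker\rho,V\otimes\Om(G))$. It is therefore zero.

For $B=V^-$ or $A^-$, let $J(B)$ be the direct limit over $n$ of
$\bigoplus_{w|p}H^1(F_{n,w},B)$. We pass to the limit in the Poitou--Tate
sequences for $V$ over the $F_n$. The local groups $H^2$ vanish in the limit,
and the inverse limit of the dual Selmer groups lies in $\Sel_S(\Om(G))=0$.
We conclude that $H^2(\Q_S/F_\infty,V)=0$, and that
$H^1(\Q_S/F_\infty,V)\to J(V^-)$ is surjective. Hence $H^1(\Q_S/F_\infty,A)$
is divisible, and its $p$-torsion subgroup maps onto that of $J(A^-)$. By the
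snake lemma, the kernel of
\begin{equation}\label{greenberg}
H^1(\Q_S/F_\infty,A)\to J(A^-)
\end{equation}
is divisible. But this kernel is $\cS(\rho/F_\infty)$. Indeed, at $p$ this is
the description of the image of the Kummer map over a deeply ramified field
\cite[Proposition 4.3]{CG}. At the other primes of $S$ there is no condition,
because the local absolute Galois groups of $F_\infty$ have order prime to
$p$. Thus $X(\rho/F_\infty)$ has no $p$-torsion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\rho$ as in Proposition \ref{descent}. By Lemma \ref{rank},
$s_S(W_n)=O(p^{2n})$. Lemma \ref{control} then shows that
\begin{equation}\label{bound}
\dim\cR(K_n)=O(p^{2n}),
\end{equation}
and that the dual of $\cR(K_\infty)$ has $\Om$-rank zero. Assertion (i)
follows from (\ref{cover}).

For (ii), fix $m$ with $s_S(W_m)<d_m$. Let $\rho'\equiv\rho\bmod p^m$, and
put $S'=S\cup S(\rho')$. Let $U_n$ be the regular representation of the layer
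of degree $p^{n-1}$ of $\Q^{\cyc}$. For $n\geq m$, the module
$\Fp[\Gal(F'_n/\Q)]$ is a successive extension of $d_n/d_m$ copies of
$W_m\otimes U_n$, which in turn is a successive extension of $p^{n-1}$ copies
of $W_m$. Every prime is finitely decomposed in $\Q^{\cyc}$, so the dimension
of $H^1(G_v,V\otimes W_m\otimes U_n)$ is bounded as $n\to\infty$, for each
$v\neq p$. By (\ref{subadd}) and (\ref{enlarge}),
\[
s_{S'}(\Fp[\Gal(F'_n/\Q)])\leq\frac{d_n}{d_m}
\bigl(p^{n-1}s_S(W_m)+O(1)\bigr).
\]
Since $[F'_n:L]=d_np^{n-1}$, Lemma \ref{notorsion} applies to $\rho'$.
\end{proof}

The bound (\ref{bound}) also gives information about elliptic curves and
class groups.

\begin{cor}\label{curves}
Let $E$ be a semistable elliptic curve over $\Q$, and let $p\geq5$ be a prime
of good ordinary reduction with $\Gal(\Q(E_p)/\Q)=GL_2(\Fp)$. For every
$m_0\geq1$, there is a $\rho$ in $\cN$, congruent to the Tate module of $E$
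modulo $p^{m_0}$, such that
\[
\rank E(K_n)+\dim\Sha(E/K_n)[p]+\dim\mathrm{Cl}(K_n)/p
=O\bigl([K_n:\Q]^{2/3}\bigr).
\]
\end{cor}

\begin{proof}
Take $\rho$ as in Proposition \ref{descent}, with $\rho_0$ the Tate module of
$E$. Since $S(\rho)$ contains the bad primes of $E$, the inclusion
(\ref{cover}) also holds for the Selmer group of $E$. Moreover, $\cR(K_n)$
contains $\Hom(\mathrm{Cl}(K_n),V)$. Now use (\ref{bound}).
\end{proof}

We end with an application to the $\MH$-conjecture. A finitely generated
$\La(G)$-module lies in $\MH$ if its quotient by its $p$-primary submodule is
finitely generated over $\La(H)$. Conjecture 5.1 of \cite{CFKSV} predicts
this for $X(\rho/F_\infty)$ when $\rho$ comes from an elliptic curve, and the
statement makes equally good sense for any $\rho$ in $\cN$. Proposition 5.6
of \cite{CFKSV} gives the vanishing of a cyclotomic $\mu$-invariant as a
sufficient condition. For a whole congruence class of newforms, this
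condition turns out to be necessary.

\begin{thm}\label{MH}
Let $\rho_0\in\cN$, and let $L$ be the field cut out by its reduction. Assume
that $X(\rho/F_\infty)$ lies in $\MH$ for every $\rho$ in $\cN$ congruent to
$\rho_0$ modulo $p$. Then $X(\rho/L^{\cyc})$ and $X(\rho/\Q^{\cyc})$ are
finitely generated over $\Zp$ for all these $\rho$, and the classical Iwasawa
$\mu$-invariant of $L^{\cyc}/L$ is zero.
\end{thm}

\begin{proof}
As the hypothesis depends only on $\rho_0$ modulo $p$, it is enough to treat
the Selmer groups of $\rho_0$. Take $\rho$ as in the proof of Theorem
\ref{main}, with $m_0=1$. Then $X(\rho/F_\infty)$ has no $p$-torsion, and so,
by hypothesis, it is finitely generated over $\La(H)$. Thus
$\cS(\rho/F_\infty)[p]^{H_1}$ is finite. The field $L^{\cyc}$ has finitely
many primes above $p$. Hence the elements of $\cR(L^{\cyc})$ whose
projections to $V^-$ vanish on the decomposition groups at these primes form
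a subgroup of finite index. By the description (\ref{greenberg}) of the
Selmer group, this subgroup maps to $\cS(\rho/F_\infty)[p]^{H_1}$, and the
kernel lies in the finite group $\Hom(H_1,V)$. So $\cR(L^{\cyc})$ is finite.

The group $\cR(L^{\cyc})$ contains all everywhere unramified homomorphisms to
$V$, which proves the last assertion. Since $S(\rho)\supset S(\rho_0)$, it
follows from (\ref{cover}) that $\cS(\rho_0/L^{\cyc})[p]$ is finite.
Restriction from $\Q^{\cyc}$ to $L^{\cyc}$ has finite kernel, so
$\cS(\rho_0/\Q^{\cyc})[p]$ is finite too. The remaining assertions follow
from Nakayama's lemma.
\end{proof}

{\bf Example.} Let $E$ be the curve $X_1(11)$, and take $p=7$. Then $a_7=-2$,
so that $E$ is ordinary at 7, and $L=\Q(E_7)$ has Galois group
$GL_2(\mathbb F_7)$, of order 2016. This is the first prime beyond $p=5$,
where the discussion of this curve in \cite{CFKSV} stops. For every $m_0$,
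Theorem \ref{main} gives a newform congruent to $E$ modulo $7^{m_0}$, whose
dual Selmer group over its $GL_2(\Z_7)$-extension is torsion and has no
$7$-torsion. By Corollary \ref{curves}, the rank of $E$ itself over the
corresponding fields $K_n$, which have degree $2016\cdot7^{3n-3}$, is
$O(7^{2n})$. Our method does not decide whether the dual Selmer group of $E$
over $\Q(E_{7^\infty})$ is torsion.

\end{document}
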